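\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Antoine's necklace, branch sets and incompressible surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57M12, 57M30; Secondary 30C65, 57K30}
\keywords{Branched cover, wild Cantor set, incompressible surface}

\begin{abstract}
We prove that Antoine's necklace is not the branch set of any discrete open map between $3$--manifolds, and that the same holds for every Cantor set defined by solid tori. This settles the standard test case of a conjecture of Church and Hemmingsen, though not the whole conjecture. The method also shows that a totally disconnected branch set must have local genus at least seven at uncountably many points. In arbitrary dimension, we show that the local index is at least six wherever the branch set has codimension greater than two.
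\end{abstract}

\maketitle

\section{Introduction}

By a branched cover we mean a continuous map $f : M \longrightarrow N$ between $n$--manifolds without boundary which is open and has discrete fibres. No smoothness or piecewise linearity is assumed. The branch set $B_f$ is the closed set of points at which $f$ fails to be a local homeomorphism.

A basic problem about these maps is to decide which sets can be branch sets. For $n=2$ the branch set is discrete, by Sto\"{\i}low's theorem. In general $\dim B_f \leq n-2$, by a theorem of Chernavskii \cite{chernavskii} and V\"ais\"al\"a \cite{vaisala}, and equality holds for every piecewise linear map that branches at all. For $n \geq 5$ equality can fail: the double suspension theorem yields a branched cover of $\mathbb{S}^5$ whose branch set is a circle \cite{churchtimourian}.

Dimension three is the subject of a conjecture that goes back to Church and Hemmingsen \cite{churchhemmingsen} in 1960: a nonempty branch set has dimension one. Equivalently, it is never totally disconnected. The question also matters in geometric function theory, since nonconstant quasiregular maps are branched covers; see the survey \cite{heinonen}.

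A covering space argument shows that the image of a totally disconnected branch set would have to be wild. This makes Antoine's necklace \cite{antoine} the natural test case. Heinonen and Rickman \cite{heinonenrickman} constructed quasiregular self-maps of $\mathbb{S}^3$ whose branch set \emph{contains} a necklace. To our knowledge it has remained undecided whether the necklace can be the entire branch set. The closest result in the negative direction that we know of is due to Aaltonen and Pankka \cite{aaltonenpankka}. They proved that the local monodromy group of a counterexample is perfect, and deduced the conjecture for maps of local multiplicity at most three. This places no restriction on the necklace, whose complement has a perfect fundamental group.

In Section \ref{sec:genusone} we solve the problem for the necklace, and for every Cantor set defined by solid tori. Theorem \ref{thm:source} shows that no such set is a branch set, whatever the degree of the map. Theorem \ref{thm:target} shows that none contains the image of a nonempty branch set. Later we extend the first result to Cantor sets of genus at most six (Theorem \ref{thm:general}). We do not prove the full conjecture: Cantor sets of larger genus are not excluded by our arguments.

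The use we make of surfaces has a parallel in the work of Barge and S\'anchez-Gabites on attractors \cite{bargesanchez}. They transport the boundary of a solid torus neighbourhood with the dynamics and observe that all its copies are incompressible in one compact manifold. The Kneser--Haken finiteness theorem then forces them into a rigid configuration. We transport the tori that define the necklace with the branched cover. Their images are singular and cross each other, but again they are incompressible in one compact manifold. Kneser--Haken finiteness, through the characteristic submanifold, trades all of them for a single family of disjoint embedded tori. When these are pulled back, each has a connected preimage, so its monodromy is transitive and abelian. It follows that the whole cover is locally regular and abelian, which is incompatible with perfectness. This last step is a wild version of the classical fact that a uniformly branched cover by a simply connected manifold is regular.

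Section \ref{sec:background} collects the background and reduces the problem to a totally ramified local model. Section \ref{sec:genusone} treats Cantor sets of genus one. Section \ref{sec:dimension} records what the argument gives in every dimension. Section \ref{sec:beyond} deals with higher genus and with iterates of self-maps.

\section{Background} \label{sec:background}

\subsection{Branched covers} \label{subsec:covers}

We use the following standard facts; see \cite{vaisala} and \cite[Section I.4]{rickman}. Let $f : M \longrightarrow N$ be a branched cover and $x \in M$. If $V$ is a small enough open ball about $f(x)$ and $U$ is the component of $f^{-1}(V)$ containing $x$, then $f : U \longrightarrow V$ is proper and onto, and $x$ is the only preimage of $f(x)$ in $U$. These sets $U$ form a neighbourhood basis at $x$.

The local index $i(x) \geq 1$ is the absolute value of the local degree of $f$ at $x$. It is multiplicative under composition, and $i(x) = 1$ exactly when $x \notin B_f$. With $U$ and $V$ as above,
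\begin{equation} \label{eq:sum}
\sum_{z \in U \cap f^{-1}(y)} i(z) = i(x) \qquad \text{for every } y \in V.
\end{equation}

We also need two facts about a closed set $X$ of dimension at most $n-3$ in an $n$--manifold. First, $X$ does not separate any connected open set \cite[Chapter IV]{hurewiczwallman}. Second, if the manifold is $\mathbb{R}^n$, Alexander duality gives
\begin{equation} \label{eq:duality}
H_1(\mathbb{R}^n \setminus X;\mathbb{Z}) \cong \check{H}^{n-2}_c(X;\mathbb{Z}) = 0,
\end{equation}
so $\pi_1(\mathbb{R}^n \setminus X)$ is perfect. Recall that a locally compact metric space has dimension zero if and only if it is nonempty and totally disconnected.

\subsection{Totally ramified models} \label{subsec:models}

The next lemma puts $f$ in a convenient local form. Passing to a point of least index is a standard device, and the perfectness of $G$ is due to Aaltonen and Pankka \cite{aaltonenpankka}.

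\begin{lemma} \label{lem:model}
Let $f : M \longrightarrow N$ be a branched cover of $n$--manifolds, $n \geq 3$. Let $\Omega \subseteq M$ be an open set such that $B_f \cap \Omega$ is nonempty and has dimension at most $n-3$. Let $d \geq 2$ be the least value of the local index on $B_f \cap \Omega$. There exist open sets $U \subseteq \Omega$ and $V \subseteq N$ such that $V \cong \mathbb{R}^n$, the set $U$ embeds in $\mathbb{R}^n$, and $f : U \longrightarrow V$ is proper. Setting $B := B_f \cap U$ and $C := f(B)$, and taking preimages in $U$, they can be chosen so that:
\begin{enumerate}
\item[(1)] $C$ is nonempty and closed in $V$, $f^{-1}(C) = B$, the map $f : B \longrightarrow C$ is a homeomorphism, and $f : U \setminus B \longrightarrow V \setminus C$ is a $d$--sheeted covering.
\item[(2)] If $V' \subseteq V$ is open, connected and meets $C$, then $f^{-1}(V')$ and $f^{-1}(V' \setminus C)$ are connected.
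\item[(3)] The monodromy group $G$ of the covering in (1) is perfect.
\item[(4)] There is an open set $U_0 \subseteq U$ with $U_0 \cong \mathbb{R}^n$ such that the monodromy maps $\pi_1(U_0 \setminus B, z)$ onto the stabilizer $H \leq G$ of a suitable base point $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $x \in B_f \cap \Omega$ with $i(x) = d$. Take $U$ and $V$ as in Subsection \ref{subsec:covers}, with $U$ contained in $\Omega$ and in a chart. Every point of $B$ has index at least $d$, so by \eqref{eq:sum} it is the only point of its fibre. Since $f$ is proper, (1) follows. In particular $\dim C \leq n-3$.

Let $V'$ be as in (2). The restriction of $f$ to a component of $f^{-1}(V')$ is open and closed as a map into $V'$, so it is onto. A point of $C \cap V'$ has a single preimage, hence there is only one component. Removing $B$ does not disconnect it. This proves (2).

Among all the sets $V'$ as in (2), choose one for which the monodromy group over $V' \setminus C$ has least order. Replace $V$ with a small open ball in this set, centred at a point of $C$, and replace $U$ with its preimage. Properties (1) and (2) persist. In addition, every $V'$ as in (2) now carries the whole monodromy group $G$. Being a quotient of $\pi_1(V \setminus C)$, the group $G$ is perfect by \eqref{eq:duality}.

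Finally, let $U_0 \subseteq U$ be an open ball about a point of $B$. By (1) and properness there is a set $V'$ as in (2) with $f^{-1}(V') \subseteq U_0$. Take $z \in f^{-1}(V' \setminus C)$. Every element of $H$ is the monodromy of a loop in $V' \setminus C$. The lift of this loop at $z$ is closed and lies in $U_0 \setminus B$. This proves (4).
\end{proof}

We refer to these data as a \emph{model} for $f$ in $\Omega$, and we identify $V$ with Euclidean space $\mathbb{R}^n$. The set $C$ has no isolated points. Otherwise (2) would provide a connected $d$--sheeted covering of a punctured ball, which is simply connected. Being closed, $C$ is therefore uncountable.

\subsection{The genus of a Cantor set} \label{subsec:genus}

A \emph{region} in an $n$--manifold is a compact $n$--dimensional submanifold whose boundary is connected and bicollared. In $\mathbb{R}^n$, both the interior and the complement of a region are connected, and a region has the same diameter as its boundary.

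Let $X$ be a closed subset of a $3$--manifold. The \emph{local genus} of $X$ at $x \in X$ is the least $g \in \{0,1,\ldots,\infty\}$ such that $x$ has arbitrarily small neighbourhoods which are regions whose boundary misses $X$ and has genus at most $g$. This is a variant of the notion introduced by \v{Z}eljko \cite{zeljko}, who requires the regions to be handlebodies. His local genus is at least as large as ours, so our lower bounds apply to it as well.

A Cantor set is \emph{defined by solid tori} if it is the intersection of a nested sequence of neighbourhoods, each a finite disjoint union of tame solid tori. Its local genus is then at most one everywhere. Antoine's necklace is obtained by placing a closed chain of small linked solid tori inside a solid torus, and repeating this inside each link. Bing's Cantor set \cite{bing} and the Bing--Whitehead Cantor sets \cite{bingwhitehead} are also defined by solid tori.

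\subsection{Surfaces in $3$--manifolds} \label{subsec:surfaces}

Let $\varphi$ be a map from a closed oriented surface into $\mathbb{R}^3$, and let $y$ be a point off its image. We write $w(\varphi,y)$ for the winding number of $\varphi$ about $y$. It is locally constant in $y$ and vanishes on the unbounded component of the complement of the image. It depends only on the homology class of $\varphi$ in $\mathbb{R}^3 \setminus \{y\}$. For a connected embedded surface it is $\pm 1$ inside and $0$ outside.

Our references for $3$--manifolds are \cite{hempel} and \cite{jaco}. The Kneser--Haken theorem \cite[III.20]{jaco} bounds the number of disjoint, pairwise nonparallel, closed incompressible surfaces in a compact orientable $3$--manifold. We need the following consequence, which is part of the characteristic submanifold theorem of Jaco and Shalen \cite{jacoshalen} and Johannson \cite{johannson}; see also \cite[Chapter IX]{jaco}. The Kneser--Haken bound is what ensures that a single $Z$ serves for all tori at once.

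\begin{theorem} \label{thm:enclosing}
Let $W$ be a compact, orientable, irreducible $3$--manifold with nonempty incompressible boundary. There is a compact submanifold $Z \subseteq W$, whose components are Seifert fibred and have only tori in their boundary, such that every $\pi_1$--injective map $\mathbb{T}^2 \longrightarrow W$ is homotopic to a map into $Z$.
\end{theorem}

For a closed orientable surface $F$, let $\chi_-(F)$ be the sum of $2g-2$ over its components of genus $g \geq 2$. The following theorem of Gabai \cite[Corollary 6.18]{gabai} is used only in Section \ref{sec:beyond}.

\begin{theorem} \label{thm:gabai}
Let $\varphi : S \longrightarrow W$ be a map from a closed oriented surface into a compact oriented $3$--manifold. Then $\varphi_*[S] \in H_2(W;\mathbb{Z})$ is represented by an embedded closed oriented surface $F$ with $\chi_-(F) \leq \chi_-(S)$.
\end{theorem}

\section{Cantor sets of genus one} \label{sec:genusone}

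This section contains two theorems. The first concerns the branch set itself.

\begin{theorem} \label{thm:source}
Let $f : M \longrightarrow N$ be a branched cover between $3$--manifolds, and let $\Omega \subseteq M$ be an open set such that $B_f \cap \Omega$ is nonempty and totally disconnected. Then $B_f$ has local genus at least two at uncountably many points of $\Omega$. In particular, $B_f$ is not Antoine's necklace, nor any other Cantor set defined by solid tori.
\end{theorem}

The second concerns its image.

\begin{theorem} \label{thm:target}
Let $f : M \longrightarrow N$ be a branched cover between $3$--manifolds. Suppose that $f(B_f)$ is contained in a closed totally disconnected set whose local genus is at most one everywhere. Then $B_f$ is empty.
\end{theorem}

In Theorem \ref{thm:source} it is essential that the necklace be an open subset of the branch set. The maps of Heinonen and Rickman \cite{heinonenrickman} show that it can be a closed subset.

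We work in a model, with the notation of Lemma \ref{lem:model}. The first two lemmas hold for every $n \geq 3$.

\begin{lemma} \label{lem:connected}
Let $R \subseteq V$ be a region whose boundary misses $C$. Suppose that $R$ meets $C$ but does not contain it. Then $f^{-1}(\partial R)$ is connected.
\end{lemma}

\begin{proof}
Both ${\rm int}\ R$ and $V \setminus R$ are connected open sets that meet $C$. Their preimages are connected by Lemma \ref{lem:model}(2). Each component of $f^{-1}(\partial R)$ is a closed bicollared hypersurface with one of these preimages on either side. If there were two components, we could find a loop in $U$ crossing each of them exactly once. This is impossible, because $U$ embeds in $\mathbb{R}^n$, where closed hypersurfaces separate.
\end{proof}

Fix two distinct points of $C$ and call their distance $\varepsilon_0$. No region of diameter less than $\varepsilon_0$ contains $C$.

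We say that a compact set $E \subseteq C$ is \emph{cut out by abelian regions} if, for every $\varepsilon > 0$, it is covered by the interiors of finitely many pairwise disjoint regions of diameter less than $\varepsilon$ whose boundaries miss $C$ and have abelian fundamental groups.

\begin{lemma} \label{lem:abelian}
For every countable set $Y \subseteq C$, some compact subset of $C \setminus Y$ is not cut out by abelian regions.
\end{lemma}

\begin{proof}
Suppose that every compact subset of $C \setminus Y$ is cut out by abelian regions. We begin with an observation. Let $R$ be a region of diameter less than $\varepsilon_0$ that meets $C$, and whose boundary misses $C$ and has an abelian fundamental group. By Lemma \ref{lem:connected}, the monodromy group over $\partial R$ is transitive. A transitive abelian permutation group acts freely. Hence every loop in $f^{-1}(\partial R)$ projects to a loop with trivial monodromy, since that monodromy fixes a sheet.
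\smallskip

{\it Claim.} The stabilizer $H$ is trivial.

{\it Proof of claim.} By Lemma \ref{lem:model}(4), it suffices to show that $f \circ \gamma$ has trivial monodromy for every loop $\gamma$ in $U_0 \setminus B$. This depends only on the free homotopy class of $\gamma$ in $U \setminus B$. Identify $U_0$ with $\mathbb{R}^n$. We may take $\gamma$ to be polygonal, and extend it to a piecewise linear map $\varphi : \mathbb{D}^2 \longrightarrow U_0$. The image of $\varphi$ has measure zero and $f^{-1}(Y)$ is countable. After an arbitrarily small translation of $\varphi$ and $\gamma$, we may therefore assume that this image misses $f^{-1}(Y)$.

Now $E := f(\varphi(\mathbb{D}^2) \cap B)$ is a compact subset of $C \setminus Y$. Choose $\varepsilon$ smaller than both $\varepsilon_0$ and the distance from $f \circ \gamma$ to $C$. Let $R_1, \ldots, R_k$ be disjoint regions of diameter less than $\varepsilon$ that cut out $E$, each of which meets $E$. They are disjoint from $f \circ \gamma$.

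The hypersurfaces $S_j := f^{-1}(\partial R_j)$ have disjoint bicollars that miss $B$ and $\gamma$. Adjust $\varphi$ inside these bicollars so that it is transverse to the $S_j$. Then $\varphi^{-1}(\bigcup_j S_j)$ is a finite union of circles. Cut $\mathbb{D}^2$ along them and let $P$ be the piece containing $\partial \mathbb{D}^2$. The set $\varphi(P)$ misses the interiors of the sets $f^{-1}(R_j)$, and so it misses $B$. Thus in $U \setminus B$ the loop $\gamma$ is a product of conjugates of loops lying in the $S_j$. By the observation above, each factor has trivial monodromy. $_{\blacksquare}$
\smallskip

Since $G$ is transitive and $H$ is trivial, $G$ has order $d$. As $C$ is uncountable, there is a point in $C \setminus Y$, and it lies in a region $R$ as in the observation. The monodromy group over $\partial R$ is a transitive abelian subgroup of $G$. It has at least $d$ elements, so it equals $G$. Therefore $G$ is both abelian and perfect, hence trivial. This contradicts $d \geq 2$.
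\end{proof}

For the rest of this section $n=3$. We say that $y \in C$ is \emph{encircled by tori} if for every neighbourhood $O$ of $y$ there is a map $t : \mathbb{T}^2 \longrightarrow O \setminus C$ with $w(t,y) \neq 0$. A map from a sphere with nonzero winding number would serve equally well, since it can be composed with a degree one map $\mathbb{T}^2 \longrightarrow \mathbb{S}^2$. The next lemma replaces these singular, mutually intersecting tori with disjoint embedded ones.

\begin{lemma} \label{lem:tori}
Let $E \subseteq C$ be a compact set all of whose points are encircled by tori. Then $E$ is cut out by abelian regions.
\end{lemma}

\begin{proof}
Let $0 < \varepsilon < \varepsilon_0$. Since $E$ is compact and totally disconnected, it has an open neighbourhood $O$ whose components have diameter less than $\varepsilon$. Winding numbers are locally constant. By compactness there are maps $t_1, \ldots, t_m : \mathbb{T}^2 \longrightarrow O \setminus C$ such that every $y \in E$ satisfies $w(t_j,y) \neq 0$ for some $j$. We may assume that each $t_j$ winds about some point of $E$.

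Take a compact polyhedral $3$--manifold in $O \setminus C$ containing the images of the $t_j$. Add to it all the bounded components of its complement that miss $C$, and call the result $W$. Then $W$ is a compact polyhedral $3$--manifold disjoint from $C$. Each component of $W$ lies in the region bounded by the outer boundary of a component of the original manifold. It therefore has diameter less than $\varepsilon$.
\smallskip

{\it Claim.} The components of $W$ are irreducible, and every $t_j$ is $\pi_1$--injective in $W$.

{\it Proof of claim.} A polyhedral sphere in the interior of $W$ bounds a ball $D \subseteq V$ of diameter less than $\varepsilon_0$. If $D$ met $C$, Lemma \ref{lem:connected} would give a connected $d$--sheeted covering of the sphere. So $D$ misses $C$. Every bounded component of $V \setminus W$ meets $C$, and it follows that $D \subseteq W$.

By the sphere theorem the components of $W$ are aspherical, so their fundamental groups are torsion free. If $t_j$ were not $\pi_1$--injective, its image in the fundamental group would be cyclic or trivial. Then $t_j$ would factor through a circle up to homotopy in $W$, and its winding number about every point of $C$ would vanish. $_{\blacksquare}$
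\smallskip

Cut $W$ along compressing disks for its boundary until none is left. This gives a manifold $W' \subseteq W$ whose components are irreducible and have incompressible boundary, and $W$ is recovered from $W'$ by attaching $1$--handles. By the Kurosh subgroup theorem, the subgroup $\mathbb{Z}^2$ carried by $t_j$ is conjugate into the fundamental group of a component of $W'$. By asphericity, $t_j$ is homotopic in $W$ to a $\pi_1$--injective map into that component.

Apply Theorem \ref{thm:enclosing} to the components of $W'$. We obtain a compact manifold $Z \subseteq W$, bounded by tori, such that every $t_j$ is homotopic in $W$ to a map into $Z$. These homotopies avoid $C$, so they preserve winding numbers about the points of $E$. Consequently every $y \in E$ lies in a bounded component of $V \setminus Z$, and hence inside one of the tori of $\partial Z$.

The regions bounded by the components of $\partial Z$ are pairwise nested or disjoint, and they have diameter less than $\varepsilon$. The maximal ones are disjoint and their interiors cover $E$.
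\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:source}]
Take a model for $f$ in $\Omega$. Let $x \in B$, and let $Q \subseteq U$ be a region that contains $x$ and whose boundary misses $B$. Orient $U$ and $V$. Since $U \setminus B$ is connected, $f$ either preserves orientation throughout $U \setminus B$ or reverses it throughout. If $y' \in V \setminus C$ is close to $f(x)$, then all its $d$ preimages are close to $x$, so they lie in $Q$. Computing the degree of $f|_Q$ at $y'$ gives
\begin{equation} \label{eq:winding}
w(f|_{\partial Q}, f(x)) = \pm d.
\end{equation}
Moreover, $f(\partial Q)$ misses $C$ because $f^{-1}(C) = B$.

If the local genus of $B_f$ at $x$ is at most one, we can take $Q$ arbitrarily small and bounded by a sphere or a torus. Then \eqref{eq:winding} shows that $f(x)$ is encircled by tori.

Suppose that the points of $B$ with local genus at least two form a countable set, and let $Y$ be its image. By Lemma \ref{lem:tori}, every compact subset of $C \setminus Y$ is cut out by abelian regions. This contradicts Lemma \ref{lem:abelian}.
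\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:target}]
Suppose that $B_f$ is nonempty, and let $X$ be the closed set containing $f(B_f)$. A connected subset of $B_f$ maps to a point of $X$, so it is a point because fibres are discrete. Thus $B_f$ is totally disconnected and $f$ has a model. Since $C \subseteq X$, every point of $C$ lies inside arbitrarily small spheres or tori that miss $C$. Lemmas \ref{lem:tori} and \ref{lem:abelian}, with $Y$ empty, give a contradiction.
\end{proof}

\begin{corollary}
Let $f$ be a nonconstant quasiregular map of a domain in $\mathbb{S}^3$ into $\mathbb{S}^3$. Then neither $B_f$ nor $f(B_f)$ is an Antoine necklace, Bing's Cantor set or a Bing--Whitehead Cantor set.
\end{corollary}

\begin{proof}
Such a map is discrete and open by Reshetnyak's theorem \cite[Section I.4]{rickman}, and all these sets are defined by solid tori.
\end{proof}

\section{Branch sets in arbitrary dimension} \label{sec:dimension}

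The perfectness of $G$ uses only that the target is a manifold. Property (4) of a model uses that the source is a manifold too, and it shows that the stabilizer $H$ is also perfect. This gives the following bound. The perfectness theorem of \cite{aaltonenpankka} already accounts for indices up to four, so the new case is index five.

\begin{theorem} \label{thm:index}
Let $f : M \longrightarrow N$ be a branched cover between $n$--manifolds, $n \geq 3$. Let $\Omega \subseteq M$ be an open set such that $B_f \cap \Omega$ has dimension at most $n-3$. Then $i(x) \geq 6$ for every $x \in B_f \cap \Omega$.
\end{theorem}

\begin{proof}
Assume that $B_f \cap \Omega$ is nonempty and take a model for $f$ in $\Omega$. By Lemma \ref{lem:model}(4) and \eqref{eq:duality}, the group $H$ is perfect. If $d \leq 5$, then $H$ permutes at most four sheets, so it is solvable and therefore trivial. Then $G$ is a perfect group of order $d$, with $2 \leq d \leq 5$, and there is no such group.
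\end{proof}

In particular, the Church--Hemmingsen conjecture holds for maps of local index at most five.

Blankinship \cite{blankinship} generalized Antoine's construction to every dimension $n \geq 3$, using copies of $\mathbb{D}^2 \times \mathbb{T}^{n-2}$ in place of solid tori. Their boundaries are $(n-1)$--tori, so the next result applies to his Cantor sets.

\begin{theorem}
Let $f : M \longrightarrow N$ be a branched cover between $n$--manifolds, $n \geq 3$. Let $X \subseteq N$ be a Cantor set that is the intersection of a nested sequence of neighbourhoods, each a finite disjoint union of regions whose boundaries have abelian fundamental groups. If $f(B_f) \subseteq X$, then $B_f$ is empty.
\end{theorem}

\begin{proof}
Otherwise $B_f$ has dimension zero, as in the proof of Theorem \ref{thm:target}, and $f$ has a model. Let $E \subseteq C$ be compact. At a late enough stage of the sequence, the regions that meet $E$ lie in $V$ and are as small as we wish. Their boundaries miss $X$, and hence $C$. So $E$ is cut out by abelian regions, contradicting Lemma \ref{lem:abelian}.
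\end{proof}

\section{Beyond genus one} \label{sec:beyond}

We return to dimension three. The proof of Theorem \ref{thm:source} used only that the winding number in \eqref{eq:winding} is nonzero. Its exact value gives more. A surface that winds $d$ times about a point can be traded for one with at least $d$ components around that point. If the original surface has small genus, one of these components must be a sphere or a torus.

\begin{theorem} \label{thm:general}
Let $f : M \longrightarrow N$ be a branched cover between $3$--manifolds, and let $\Omega \subseteq M$ be an open set such that $B_f \cap \Omega$ is nonempty and totally disconnected. Let $d$ be the least local index on $B_f \cap \Omega$. Then $B_f$ has local genus at least $d+1 \geq 7$ at uncountably many points of $\Omega$.
\end{theorem}

\begin{proof}
We have $d \geq 6$ by Theorem \ref{thm:index}. Take a model for $f$ in $\Omega$.
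\smallskip

{\it Claim.} If the local genus of $B_f$ at $x \in B$ is at most $d$, then $f(x)$ is encircled by tori.

{\it Proof of claim.} Let $O$ be an open neighbourhood of $f(x)$ in $V$. Choose a region $Q \subseteq f^{-1}(O)$ that contains $x$ and whose boundary misses $B$ and has genus at most $d$. Let $W \subseteq O \setminus C$ be a compact polyhedral $3$--manifold containing $f(\partial Q)$. By Theorem \ref{thm:gabai}, the class of $f|_{\partial Q}$ in $H_2(W;\mathbb{Z})$ is represented by an embedded surface $F$ with $\chi_-(F) \leq 2d-2$.

By \eqref{eq:winding}, the winding number of $F$ about $f(x)$ is $\pm d$. Each component of $F$ contributes $0$ or $\pm 1$, so at least $d$ components enclose $f(x)$. If all of these had genus at least two, we would have $\chi_-(F) \geq 2d$. Hence one of them is a sphere or a torus. $_{\blacksquare}$
\smallskip

Suppose that the points of $B$ with local genus greater than $d$ form a countable set, and let $Y$ be its image. By the claim and Lemma \ref{lem:tori}, every compact subset of $C \setminus Y$ is cut out by abelian regions. This contradicts Lemma \ref{lem:abelian}.
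\end{proof}

For a self-map, the bound can be improved by iteration.

\begin{corollary}
Let $f : M \longrightarrow M$ be a branched cover of a $3$--manifold. Suppose that $B_f$ is totally disconnected and that $f^{-1}(B_f) = B_f$. Then the local genus of $B_f$ is unbounded on every nonempty open subset of $B_f$.
\end{corollary}

\begin{proof}
For each $k \geq 1$, the branch set of $f^k$ is $\bigcup_{0 \leq j < k} f^{-j}(B_f) = B_f$. The forward orbit of a point of $B_f$ stays in $B_f$. By Theorem \ref{thm:index} and multiplicativity, the local index of $f^k$ is at least $6^k$ throughout $B_f$. Theorem \ref{thm:general}, applied to $f^k$, gives points of local genus greater than $6^k$ in every nonempty open subset of $B_f$.
\end{proof}

\begin{remark}
The argument stops at tori for a definite reason. A connected covering of a torus is regular, and this is what makes $H$ trivial in Lemma \ref{lem:abelian}. Surfaces of higher genus have connected irregular coverings. The smallest case that our results leave open is that of local index six, with $G = A_6$ and $H = A_5$, where the branch set has local genus seven and its image has local genus two. We do not know whether it occurs.
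\end{remark}

\begin{thebibliography}{99}

\bibitem{aaltonenpankka}
M.~Aaltonen and P.~Pankka.
\newblock Local monodromy of branched covers and dimension of the branch set.
\newblock {\em Ann. Acad. Sci. Fenn. Math.}, 42:487--496, 2017.

\bibitem{antoine}
L.~Antoine.
\newblock Sur l'hom\'eomorphie de deux figures et de leurs voisinages.
\newblock {\em J. Math. Pures Appl.}, 86:221--325, 1921.

\bibitem{bargesanchez}
H.~Barge and J.~J. S\'anchez-Gabites.
\newblock Knotted toroidal sets, attractors and incompressible surfaces.
\newblock arXiv:2212.14642, 2022.

\bibitem{bing}
R.~H. Bing.
\newblock A homeomorphism between the $3$-sphere and the sum of two solid horned spheres.
\newblock {\em Ann. of Math. (2)}, 56:354--362, 1952.

\bibitem{blankinship}
W.~A. Blankinship.
\newblock Generalization of a construction of Antoine.
\newblock {\em Ann. of Math. (2)}, 53:276--297, 1951.

\bibitem{chernavskii}
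A.~V. Chernavskii.
\newblock Finite-to-one open mappings of manifolds.
\newblock {\em Mat. Sb. (N.S.)}, 65:357--369, 1964.

\bibitem{churchhemmingsen}
P.~T. Church and E.~Hemmingsen.
\newblock Light open maps on $n$-manifolds.
\newblock {\em Duke Math. J.}, 27:527--536, 1960.

\bibitem{churchtimourian}
P.~T. Church and J.~G. Timourian.
\newblock Differentiable maps with small critical set or critical set image.
\newblock {\em Indiana Univ. Math. J.}, 27:953--971, 1978.

\bibitem{gabai}
D.~Gabai.
\newblock Foliations and the topology of $3$-manifolds.
\newblock {\em J. Differential Geom.}, 18:445--503, 1983.

\bibitem{bingwhitehead}
D.~Garity, D.~Repov\v{s}, D.~Wright, and M.~\v{Z}eljko.
\newblock Distinguishing Bing--Whitehead Cantor sets.
\newblock {\em Trans. Amer. Math. Soc.}, 363:1007--1022, 2011.

\bibitem{heinonen}
J.~Heinonen.
\newblock The branch set of a quasiregular mapping.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Beijing, 2002)}, volume~II, pages 691--700.

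\bibitem{heinonenrickman}
J.~Heinonen and S.~Rickman.
\newblock Quasiregular maps $\mathbf{S}^3 \to \mathbf{S}^3$ with wild branch sets.
\newblock {\em Topology}, 37:1--24, 1998.

\bibitem{hempel}
J.~Hempel.
\newblock {\em 3-manifolds}.
\newblock Princeton University Press, 1976.

\bibitem{hurewiczwallman}
W.~Hurewicz and H.~Wallman.
\newblock {\em Dimension theory}.
\newblock Princeton University Press, 1941.

\bibitem{jaco}
W.~Jaco.
\newblock {\em Lectures on three-manifold topology}, volume~43 of {\em CBMS Regional Conference Series in Mathematics}.
\newblock American Mathematical Society, 1980.

\bibitem{jacoshalen}
W.~Jaco and P.~B. Shalen.
\newblock Seifert fibered spaces in $3$-manifolds.
\newblock {\em Mem. Amer. Math. Soc.}, 21(220), 1979.

\bibitem{johannson}
K.~Johannson.
\newblock {\em Homotopy equivalences of $3$-manifolds with boundaries}, volume 761 of {\em Lecture Notes in Mathematics}.
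\newblock Springer-Verlag, 1979.

\bibitem{rickman}
S.~Rickman.
\newblock {\em Quasiregular mappings}.
\newblock Springer-Verlag, 1993.

\bibitem{vaisala}
J.~V\"ais\"al\"a.
\newblock Discrete open mappings on manifolds.
\newblock {\em Ann. Acad. Sci. Fenn. Ser. A I}, 392, 1966.

\bibitem{zeljko}
M.~\v{Z}eljko.
\newblock Genus of a Cantor set.
\newblock {\em Rocky Mountain J. Math.}, 35:349--366, 2005.

\end{thebibliography}

\end{document}
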